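\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{Nonlinear Landau damping for cold and multiphasic solutions\\ of the Vlasov--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for solutions of the Vlasov--Poisson equation on $\T^d$ that are only measures in velocity, in every dimension and for both signs of the interaction. The solutions are superpositions of expanding cold phases, each with Gevrey regularity of index $\gamma>1/3$. If the phases are sufficiently wound around the torus and the velocity marginal is Penrose stable, then the multiphasic representation is global, the field decays like $e^{-ct^\gamma}$, and the solution converges weakly to a smooth homogeneous equilibrium. The distribution function need not be close to equilibrium in any strong norm: it may be a sum of Dirac masses in velocity at every time and position.

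As an application, consider a Gevrey monokinetic datum whose velocity gradient has no eigenvalue in $(-\infty,0]$ on the support of the density. At weak coupling it generates a unique global solution, which develops of order $t^d$ interpenetrating streams and relaxes weakly to a warm plasma. This answers, for Landau damping, a question of Baradat, Ertzbischoff and Han-Kwan on the long-time use of the multiphasic formulation.
\end{abstract}

\section{Introduction}

We first give two motivations and introduce the formulation used throughout (Section~\ref{s:mot}). The results are stated in Section~\ref{s:res}, and their proof is outlined in Section~\ref{s:strat}.

\subsection{Motivations and framework}\label{s:mot}

Let $d\ge1$, and equip $\T^d=\R^d/(2\pi\Z)^d$ with its normalized Lebesgue measure. We study
\begin{equation}\label{VP}
\left\{\begin{gathered}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
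E=-\nabla U,\qquad -\Delta U=\kappa\Big(\rho-\int_{\T^d}\rho\Big),\qquad \rho=\int f(t,x,\mathrm dv).
\end{gathered}\right.
\end{equation}
The coupling constant $\kappa$ is positive for electrons and negative for gravitation. By a \emph{solution} we mean a narrowly continuous curve of finite nonnegative measures that satisfies \eqref{VP} in distributions, with $\rho$ bounded on bounded time intervals. By Loeper's theorem \cite{Loe}, whose proof is the same on the torus and for either sign, a given initial measure has at most one such solution.

\paragraph{Notation and functional spaces.} We fix $\gamma\in(1/3,1)$ and an integer $m>1+d/2$. We write $\jp\eta=(1+|\eta|^2)^{1/2}$ and
\[
\widehat g(\eta)=\int_{\R^d}e^{-i\eta\cdot y}g\dd y,\qquad
\widehat f(k,\xi)=\int e^{-ik\cdot x-i\xi\cdot v}\dd f,\qquad \widehat\rho_k=\widehat f(k,0).
\]
The Gevrey class $\mathcal G^\gamma$ is defined by the bounds $|\partial^\beta g|\le C^{|\beta|+1}(\beta!)^{1/\gamma}$. A family is bounded in $\mathcal G^\gamma$ if $C$ can be chosen uniformly. On $\R^d$ we use the norms
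\[
\|g\|_{\lambda,s}=\big\|e^{\lambda\jp D^\gamma}\jp D^sg\big\|_{L^2}.
\]
A velocity profile $F$ is \emph{Penrose stable with constant $c_0>0$} if
\begin{equation}\label{Pen}
\Big|1+\kappa\int_0^\infty e^{-z\tau}\,\tau\,\widehat F(k\tau)\dd\tau\Big|\ge c_0
\qquad\text{for all }k\in\Z^d\setminus\{0\},\ \operatorname{Re}z\ge0 .
\end{equation}
Maxwellians satisfy this condition for every $\kappa\geq0$.

\paragraph{Motivation I: Landau damping for rough velocity distributions.}
The nonlinear theory on the torus rests on the following result.

\begin{Thm}[from \cite{MV,BMM}, informal statement]
Let $F$ be a sufficiently regular Penrose stable profile. If $f_0-F$ is small in a weighted Gevrey norm of index $\gamma>1/3$ in $(x,v)$, then the field decays like $e^{-ct^\gamma}$ and $f(t)$ converges weakly to a homogeneous equilibrium.
\end{Thm}

A shorter proof is given in \cite{GNR}, and the endpoint $\gamma=1/3$ is reached in \cite{IPWW}. Damped solutions with prescribed behaviour at infinity go back to \cite{CM,HV}. In these works, regularity in velocity is converted into decay in time. With too little of it one meets echo cascades \cite{Bed} and undamped waves \cite{LZ}. Sums of Dirac masses in velocity look like the worst case. For instance, replacing a Maxwellian by a fine grid of cold beams makes it linearly unstable \cite{Daw}.

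Baradat, Ertzbischoff and Han-Kwan \cite{BEH} recently built a Cauchy theory for solutions that are measures in velocity. Following Zakharov \cite{Zak} and Grenier \cite{Gre}, they write
\begin{equation}\label{multi}
f=\int_I\rho^\alpha\otimes\delta_{v=v^\alpha}\dd\mu(\alpha),\qquad
\partial_t\rho^\alpha+\Div(\rho^\alpha v^\alpha)=0,\qquad \partial_tv^\alpha+(v^\alpha\cdot\nabla)v^\alpha=E,
\end{equation}
and obtain local well-posedness and nonlinear instability for \eqref{VP}. See \cite{BCH} for a numerical scheme of this type. At the end of their Section~1.2.2, they leave open whether such a representation can also describe long-time stability, and Landau damping in particular.

\paragraph{Motivation II: cold data after the streams have crossed.}
Little is known globally in time for monokinetic data $\rho_0\otimes\delta_{v=v_0}$. In dimension one, global measure solutions exist \cite{ZM}, but their density may concentrate and they need not be unique \cite{MMZ}. On the whole space, an expanding velocity field can keep a fluid smooth for all time. This idea is due to Grassin and Serre \cite{GS} and applies to Euler--Poisson systems \cite{DD}; the flow then has a single stream and disperses.

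On the torus nothing disperses. An expanding cloud runs into itself again and again, and each new pair of streams may feed a two-stream instability. We know of no earlier result giving global regularity, or the asymptotic state, in this situation.

\paragraph{The expanding multiphasic formulation.}
We let the phases in \eqref{multi} live on the covering space $\R^d$, and describe them in the variable $y=x/t$:
\[
\rho^\alpha(t,x)=(2\pi/t)^d\,r^\alpha(t,x/t),\qquad v^\alpha(t,x)=\frac{x+p^\alpha(t,x/t)}{t}.
\]

\begin{Def}
Let $(I,\mu)$ be a probability space. The class $\mathcal P(\lambda,A,R)$ consists of the measurable families $(\boldsymbol r,\boldsymbol p)=(r^\alpha,p^\alpha)_{\alpha\in I}$, with $r^\alpha:\R^d\to\R_+$ and $p^\alpha:\R^d\to\R^d$, such that for every $\alpha$
\[
\|r^\alpha\|_{\lambda,m}+\|p^\alpha\|_{\lambda,m+1}\le A,\qquad \supp r^\alpha\cup\supp p^\alpha\subset B(c^\alpha,R).
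\]
Balls are closed, and the centres $c^\alpha$ are measurable and otherwise arbitrary. For $t\ge1$, the measure $f=\mathcal I_t(\boldsymbol r,\boldsymbol p)$ on $\T^d\times\R^d$ is defined by
\begin{equation}\label{It}
\int\varphi\dd f=\int_I\int_{\R^d}\varphi\Big(ty,\,y+\frac{p^\alpha(y)}t\Big)r^\alpha(y)\dd y\dd\mu(\alpha).
\end{equation}
\end{Def}

Equivalently, with $y_n=(x+2\pi n)/t$,
\begin{equation}\label{atoms}
f(x,\cdot)=\Big(\frac{2\pi}t\Big)^d\int_I\sum_{n\in\Z^d}r^\alpha(y_n)\,\delta_{v=y_n+p^\alpha(y_n)/t}\dd\mu(\alpha).
\end{equation}
Thus $t$ measures how often a phase winds around the torus. The density $\rho$ is bounded. If $I$ is countable, $f(x,\cdot)$ is purely atomic for every $x$.

\subsection{Overview of the results}\label{s:res}

Our main result contains no smallness assumption on the size of the phases or on the coupling.

\begin{Thm}[Landau damping for multiphasic solutions]\label{main}
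Let $\lambda_0,A,R,c_0,\bar\kappa>0$. There is $T_*\ge1$, depending only on these numbers and on $d,m,\gamma$, with the following property. Let $|\kappa|\le\bar\kappa$, $t_0\ge T_*$ and
\[
f(t_0)=\mathcal I_{t_0}(\boldsymbol r_0,\boldsymbol p_0),\qquad(\boldsymbol r_0,\boldsymbol p_0)\in\mathcal P(\lambda_0,A,R).
\]
Assume that the velocity marginal $F_0$ of $f(t_0)$ is Penrose stable with constant $c_0$. Then \eqref{VP} has a unique solution on $[t_0,\infty)$ with this datum, and the following holds with $\lambda_1=\lambda_0/2$.
\begin{enumerate}
\item \emph{The representation is global.} For all $t\ge t_0$, we have $f(t)=\mathcal I_t(\boldsymbol r(t),\boldsymbol p(t))$ with $(\boldsymbol r(t),\boldsymbol p(t))\in\mathcal P(\lambda_1,2A,R+2)$.
\item \emph{The density is damped.} For all $k\ne0$ and $t\geq t_0$, we have $|\widehat\rho_k(t)|\le e^{-\lambda_1|kt|^\gamma}$.
\item \emph{The solution relaxes.} There is a function $F_\infty\ge0$ with $\|F_\infty\|_{\lambda_1,m}\le2A$ such that $f(t)$ converges narrowly to $F_\infty(v)\dd x\dd v$. More precisely, for all $\xi\in\R^d$ and $k\neq0$,
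\[
|\widehat f(t,0,\xi)-\widehat F_\infty(\xi)|\le C|\xi|e^{-\lambda_1t^\gamma},\qquad
|\widehat f(t,k,\xi)|\le C_\xi e^{-\lambda_1|kt|^\gamma}.
\]
\end{enumerate}
\end{Thm}

The integral in \eqref{Pen} converges for $F_0$, by \eqref{F0} below. A first consequence is that a stable equilibrium can be discretized into cold beams without losing Landau damping, provided the beams are slightly tilted.

\begin{Cor}[Tilted beams]\label{beams}
Let $F\geq0$ be Penrose stable, and either a Maxwellian or a compactly supported function in $\mathcal G^\gamma$. For all sufficiently small $h>0$, the datum
\[
f_0(x,\cdot)=h^d\sum_{n\in\Z^d}F(v_n(x))\,\delta_{v=v_n(x)},\qquad v_n(x)=h\Big(n+\frac x{2\pi}\Big),
\]
generates a global solution that is purely atomic in velocity at every $(t,x)$. Its field is $O(e^{-c(t+1/h)^\gamma})$. It converges narrowly to a smooth equilibrium $F_\infty$ with $|\widehat F_\infty(\xi)-\widehat F(\xi)|\le C|\xi|e^{-ch^{-\gamma}}$.
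\end{Cor}

\begin{proof}
Write $F=\sum_{j\in\Z^d}F_j$ using the integer translates of a compactly supported Gevrey partition function. For $\lambda_0$ small, $A=\sum_j\|F_j\|_{\lambda_0,m}$ is finite. Discard the vanishing pieces and set $\mu(\{j\})=\|F_j\|_{\lambda_0,m}/A$, $r_0^j=F_j/\mu(\{j\})$ and $p^j_0=0$. Apply Theorem~\ref{main} with $t_0=2\pi/h$ and translate time.
\end{proof}

The second theorem starts from periodic data of the form \eqref{multi}, before any winding has taken place.

\begin{Thm}[Global existence and relaxation for cold data]\label{cold}
Let $(\rho_0^\alpha,v_0^\alpha)_{\alpha\in I}$ be a measurable family, bounded in $\mathcal G^\gamma(\T^d)$, with $\rho_0^\alpha\ge0$. Assume that for some $c_1>0$,
\begin{equation}\label{exp}
\det\big((1-\tau)\mathrm{Id}+\tau Dv_0^\alpha(x)\big)\ge c_1
\qquad\text{for all }\alpha\in I,\ x\in\supp\rho_0^\alpha,\ \tau\in[0,1].
\end{equation}
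There are $\kappa_0,c,C>0$ such that, for $|\kappa|\le\kappa_0$, the datum $f_0=\int_I\rho_0^\alpha\otimes\delta_{v=v_0^\alpha}\dd\mu(\alpha)$ generates a unique global solution of \eqref{VP}. It satisfies
\[
|\widehat\rho_k(t)|\le Ce^{-c|k|^\gamma(1+t)^\gamma},\qquad k\ne0,\ t\ge0,
\]
and converges narrowly to a homogeneous equilibrium $F_\infty\in\mathcal G^\gamma(\R^d)$.

If $I$ is finite and $f_0\neq0$, then $f(t,x,\cdot)$ is a finite sum of Dirac masses for every $(t,x)$. For large $t$, their number lies between $ct^d$ and $Ct^d$.
\end{Thm}

We make four comments on these statements.
\begin{itemize}
\item For a monokinetic datum, \eqref{exp} says that $Dv_0$ has no eigenvalue in $(-\infty,0]$ on $\supp\rho_0$. This is the spectral condition of \cite{GS}. Vorticity and colliding clouds are allowed.
\item By scaling, the smallness of $\kappa$ can be traded for speed. For any given $\kappa$, Theorem~\ref{cold} applies to the velocities $Hv_0^\alpha$ once $H$ is large.
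\item Theorem~\ref{main} also covers distributions $g(x-t_0v,v)$, where $g\ge0$ is Gevrey and compactly supported in $v$, and of any size. One takes $\alpha\in[0,2\pi)^d$, $r^\alpha(y)=g(\alpha,y-\alpha/t_0)$, and $p^\alpha=-\alpha$ near $\supp r^\alpha$. Mixtures of smooth and atomic parts are therefore included.
\item The convergence is necessarily weak. In Corollary~\ref{beams}, $f(t)$ is singular with respect to its limit at all times. The regularity that produces damping is regularity \emph{along the phases}, and none is needed across them.
\end{itemize}

\begin{Rem}[Limits of the results]
Streams cross, but no phase folds, so caustics are not treated. Since $\det Dv_0^\alpha$ has zero mean on the torus, \eqref{exp} forces each $\rho_0^\alpha$ to vanish somewhere. We also do not reach the endpoint $\gamma=1/3$.
\end{Rem}

\subsection{Strategy of proof and structure of the paper}\label{s:strat}

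In the variables $(r,p)$, the nonlinear terms of the Euler equations carry the integrable factor $t^{-2}$. These variables are a fluid version of the pseudo-conformal ones used on $\R^3$ in \cite{FOPW}. On the torus they have a second advantage: $\widehat\rho_k(t)$ is the average of $\widehat{r^\alpha}(t,kt)$, so uniform regularity of the phases is already a damping statement.

We propagate this regularity by Gevrey energy estimates with a decreasing radius \cite{LO}. As in \cite{MV,BMM,GNR}, we couple them with a Volterra equation for the density, split into transport and reaction parts. The difficulty is that the kernel coupling the modes $k$ and $\ell$ has no decay in $k-\ell$ and no small amplitude, whereas the usual proofs use both. Three arguments replace them.
\begin{itemize}
\item A contour shift bounds the Fourier transform of a curved phase with no loss of Gevrey radius (Lemma~\ref{osc}).
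\item A second energy estimate, with a larger radius and allowed to grow exponentially, controls the modes $|k|>t^2$ (Lemma~\ref{phases}).
\item For $|k|\le t^2$, counting lattice points near a segment shows that the echoes are small at late times (Lemma~\ref{kernel}).
\end{itemize}
The last two arguments each use $\gamma>1/3$. Section~\ref{s:gen} collects the general estimates. Theorem~\ref{main} is proved in Section~\ref{s:main}, and Theorem~\ref{cold} in Section~\ref{s:cold}.

\section{General estimates on expanding multiphasic systems}\label{s:gen}

\subsection{The system under study}

Fix $\gamma'\in(\gamma,1)$ and a cutoff $\chi$ equal to $1$ on $B(0,R+1)$, supported in $B(0,R+2)$, with $|\widehat\chi(\eta)|\le Ce^{-|\eta|^{\gamma'}}$. For $t\geq t_0\ge1$ we consider
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tr^\alpha+t^{-2}\Div(r^\alpha p^\alpha)=0,\\
&\partial_tp^\alpha+t^{-2}(p^\alpha\cdot\nabla)p^\alpha=G^\alpha:=t\,\chi(y-c^\alpha)\,E(t,ty),\\
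&E(t,x)=-i\kappa\sum_{k\ne0}\frac k{|k|^2}\,\widehat\rho_k(t)\,e^{ik\cdot x},\qquad
\widehat\rho_k(t)=\int_I\widehat{r^\alpha}(t,kt)\dd\mu(\alpha).
\end{aligned}\right.
\end{equation}
The cutoff keeps $p^\alpha$ compactly supported and does not affect the particles.

\begin{Lem}[Link with the Vlasov equation]\label{link}
Let $(\boldsymbol r,\boldsymbol p)$ be a smooth solution of \eqref{sys} with $\supp r^\alpha(t)\subset B(c^\alpha,R+1)$. Then $f(t)=\mathcal I_t(\boldsymbol r(t),\boldsymbol p(t))$ solves \eqref{VP}, and for $k\ne0$
\begin{equation}\label{Duh}
\widehat\rho_k(t)=\widehat f\big(t_0,k,k(t-t_0)\big)-\kappa\sum_{\ell\ne0}\int_{t_0}^t(t-s)\frac{k\cdot\ell}{|\ell|^2}\,\widehat\rho_\ell(s)\,\widehat f\big(s,k-\ell,k(t-s)\big)\dd s .
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{It},
\begin{equation}\label{fhat}
\widehat f(t,k,\xi)=\int_I\int r^\alpha\,e^{-i(kt+\xi)\cdot y}\,e^{-i\xi\cdot p^\alpha/t}\dd y\dd\mu(\alpha).
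\end{equation}
Taking $\xi=0$ shows that $E$ is the field of $f$. The density $r^\alpha$ is transported by the flow $\dot Y=t^{-2}p^\alpha(t,Y)$. On its support, $X=tY$ and $V=Y+p^\alpha(t,Y)/t$ satisfy $\dot X=V$ and $\dot V=E(t,X)$. Hence $f$ solves \eqref{VP}. Testing the equation against $e^{-ik\cdot(x+(t-s)v)}$ for $s\in[t_0,t]$ gives \eqref{Duh}.
\end{proof}

\subsection{Bounds in high regularity}

To justify computations with smooth solutions, we also use \emph{truncated} norms, in which $\jp\eta^\gamma$ is replaced by $\min(\jp\eta,L)^\gamma$ for some $L\ge1$. In this subsection $\phi$ denotes either function, and constants do not depend on $L$. Since $(a+b)^\gamma\le a^\gamma+\gamma a^{\gamma-1}b$, we have
\begin{equation}\label{conc}
\phi(\eta+\eta')\le\phi(\eta)+\gamma\phi(\eta')\quad\text{if }|\eta'|\le\jp\eta,\qquad\qquad|\nabla\phi(\eta)|\le\frac{\phi(\eta)}{\jp\eta}.
\end{equation}
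In particular $\phi$ is subadditive. For $\nu,s\ge0$, set $W(\eta)=e^{\nu\phi(\eta)}\jp\eta^s$.

\begin{Lem}[Sampling]\label{samp}
Let $\nu\le\lambda_0$ and $t\ge1$, and let each $r^\alpha$ be supported in a ball of radius $R+2$. Then, with $C$ independent of $t$ and $\nu$,
\begin{align}
\Big(\sum_{k\ne0}W(kt)^2|\widehat\rho_k|^2\Big)^{1/2}&\le C\sup_\alpha\|r^\alpha\|_{\nu,s},\label{samp1}\\
\|G^\alpha\|_{\nu,s+1}&\le C|\kappa|\,t^2\Big(\sum_{k\ne0}W(kt)^2|\widehat\rho_k|^2\Big)^{1/2}.\label{samp2}
\end{align}
\end{Lem}

\begin{proof}
We have $W(\eta+\eta')\le CW(\eta)W(\eta')$, and $\omega=W|\widehat\chi|$ decays rapidly. The points $kt$ are $1$-separated, so the kernel $\omega(kt-\eta)$ has bounded sums in $k$ and bounded integrals in $\eta$. By Schur's test it is bounded from $L^2(\R^d)$ to $\ell^2(\Z^d)$, and so is its adjoint.

For \eqref{samp1}, write $r^\alpha=\widetilde\chi r^\alpha$ with a larger cutoff of the same kind, and then integrate in $\alpha$. For \eqref{samp2}, use the adjoint with the index $s+1$, and note that $t\jp{kt}/|k|\le2t^2$.
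\end{proof}

The force thus gains one derivative over the densities, which is the setting of \cite[Chapter~2]{BEH}.

\begin{Prop}[Local well-posedness]\label{lwp}
For data in $\mathcal P(\lambda_0,A,R)$ at time $t_0\ge1$, system \eqref{sys} has a unique maximal solution on an interval $[t_0,T_{\max})$. It is supported in $B(c^\alpha,R+2)$ and satisfies $r^\alpha\geq0$. It is locally Lipschitz in time with values in every $H^s$, uniformly in $\alpha$. If $T_{\max}<\infty$, then $\sup_\alpha(\|r^\alpha\|_{H^m}+\|p^\alpha\|_{H^{m+1}})$ is unbounded.
\end{Prop}

\begin{proof}
In the time variable $-1/t$, \eqref{sys} is a pressureless Euler system. By Lemma~\ref{samp} with $\nu=0$, its force is linear in $\boldsymbol r$ and bounded from $H^s$ to $H^{s+1}$ for every $s\ge0$. The classical iteration by linear transport equations is then bounded in $H^m\times H^{m+1}$ and contracting in $L^2\times H^1$ for short times, uniformly in $\alpha$. Each iterate vanishes outside $B(c^\alpha,R+2)$. The usual tame estimates propagate the higher norms.
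\end{proof}

In the next lemma, one factor of each product is measured with the strictly smaller radius $\gamma\nu$.

\begin{Lem}[Tame Gevrey estimates]\label{tame}
There is $C_0=C_0(d,m,\gamma)$ such that, for $s\in\{m,m+1\}$ and $\nu\ge0$,
\begin{equation}\label{prod}
\|gh\|_{\nu,s}\le C_0\big(\|g\|_{\gamma\nu,m}\|h\|_{\nu,s}+\|g\|_{\nu,s}\|h\|_{\gamma\nu,m}\big).
\end{equation}
Moreover, suppose that $\partial_tg+t^{-2}p\cdot\nabla g=H$ and that $\nu=\nu(t)$ satisfies $\dot\nu\le-C_0t^{-2}\nu\|p\|_{\gamma\nu,m}$. Then
\begin{equation}\label{transp}
\frac{\mathrm d}{\mathrm dt}\|g\|_{\nu,s}\le C_0t^{-2}\big(\|p\|_{\gamma\nu,m}\|g\|_{\nu,s}+\|g\|_{\gamma\nu,m}\|p\|_{\nu,s}\big)+\|H\|_{\nu,s}.
\end{equation}
\end{Lem}

\begin{proof}
Since $m>1+d/2$, we have $\|\jp\eta e^{\gamma\nu\phi}\widehat g\|_{L^1}\le C\|g\|_{\gamma\nu,m}$. By \eqref{conc}, $W(\eta+\eta')\le CW(\eta)e^{\gamma\nu\phi(\eta')}$ when $|\eta'|\le|\eta|$. Young's inequality gives \eqref{prod}.

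For \eqref{transp} we commute $W(D)$ with $p\cdot\nabla$. Let $\eta$ be the frequency of $g$ and $\eta'$ that of $p$. If $|\eta'|\le|\eta|$, then
\[
|\eta|\,|W(\eta+\eta')-W(\eta)|\le C\jp{\eta'}e^{\gamma\nu\phi(\eta')}\,W(\eta)\Big(1+\nu\sqrt{\phi(\eta)\phi(\eta+\eta')}\Big).
\]
For $|\eta'|\le|\eta|/2$ this follows from the mean value theorem and \eqref{conc}. Otherwise $|\eta|\le2|\eta'|$, and we bound the two weights separately. If $|\eta'|\ge|\eta|$, the left side is at most $C\jp\eta e^{\gamma\nu\phi(\eta)}W(\eta')$.

The remaining term $\langle p\cdot\nabla Wg,Wg\rangle$ is bounded by $\|\Div p\|_{L^\infty}\|g\|_{\nu,s}^2$. Therefore
\[
|\langle W(p\cdot\nabla g),Wg\rangle|\le C_0\|p\|_{\gamma\nu,m}\big(\|g\|_{\nu,s}^2+\nu\|\phi^{1/2}Wg\|_{L^2}^2\big)+C_0\|g\|_{\gamma\nu,m}\|p\|_{\nu,s}\|g\|_{\nu,s}.
\]
In $\frac12\frac{\mathrm d}{\mathrm dt}\|g\|_{\nu,s}^2$, the derivative of the weight contributes $\dot\nu\|\phi^{1/2}Wg\|_{L^2}^2$. By assumption, it absorbs the term containing $\phi^{1/2}$.
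\end{proof}

We apply this to \eqref{sys}, with $H=-t^{-2}r^\alpha\Div p^\alpha$ in the first equation. Suppose that $\|r^\alpha\|_{\gamma\nu,m}+\|p^\alpha\|_{\gamma\nu,m+1}\le B$ and $\dot\nu\le-C_0B\nu t^{-2}$. Then
\begin{equation}\label{energy}
\begin{aligned}
\tfrac{\mathrm d}{\mathrm dt}\|r^\alpha\|_{\nu,m}&\le CBt^{-2}\big(\|r^\alpha\|_{\nu,m}+\|p^\alpha\|_{\nu,m+1}\big),\\
\tfrac{\mathrm d}{\mathrm dt}\|p^\alpha\|_{\nu,m+1}&\le CBt^{-2}\|p^\alpha\|_{\nu,m+1}+\|G^\alpha\|_{\nu,m+1}.
\end{aligned}
\end{equation}
We always integrate such inequalities for the truncated norms and then let $L\to\infty$.

\subsection{The Fourier transform of a phase}

The following estimate takes the place of regularity of $f$. It is essential that the radius $\nu$ in the conclusion is the one in the hypothesis.

\begin{Lem}\label{osc}
Let $\nu\le\lambda_0$. Let $r$ be supported in a ball of radius $R+2$, let $p$ be real, and assume $\|r\|_{\nu,m}+\|p\|_{\nu,m+1}\le2A$. Then for all $\zeta,\theta\in\R^d$,
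\[
\Big|\int r\,e^{-i\zeta\cdot y}e^{-i\theta\cdot p}\dd y\Big|\le C\min\Big\{1,\ \jp\theta\exp\big(-\nu\jp\zeta^\gamma+C|\theta|\jp\zeta^{\gamma-1}\big)\Big\},
\]
where $C$ depends only on $d,m,\gamma,\lambda_0,A,R$.
\end{Lem}

\begin{proof}
The first bound is $\|r\|_{L^1}\le C$, and we may assume $\zeta\neq0$. Set $Z=\jp\zeta$. Writing $r=\widetilde\chi r$ as in Lemma~\ref{samp} gives $|\widehat r(\zeta)|\le Ce^{-\nu Z^\gamma}$. It remains to bound
\[
\int r\,(e^{-i\theta\cdot p}-1)\,e^{-i\zeta\cdot y}\dd y .
\]
Let $r_Z,p_Z$ be the projections of $r,p$ on the frequencies $\jp\eta\le Z$. They are entire, real on $\R^d$, and within $2Ae^{-\nu Z^\gamma}$ of $r,p$ in $L^2$. By Cauchy--Schwarz, replacing $(r,p)$ by $(r_Z,p_Z)$ changes the integral by at most $C|\theta|e^{-\nu Z^\gamma}$.

Let $a=\nu Z^{\gamma-1}\zeta/|\zeta|$. For $\jp\eta\le Z$ we have $|a||\eta|\le\nu\jp\eta^\gamma$. Hence
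\[
\|r_Z(\cdot-ia)\|_{L^2}+\|p_Z(\cdot-ia)\|_{L^2}\le2A,\qquad
|\operatorname{Im}p_Z(y-ia)|\le|p_Z(y-ia)-p_Z(y)|\le C|a| .
\]
The same bounds hold for the shifts $\tau a$ with $0\le\tau\le1$, so we may move the integration from $\R^d$ to $\R^d-ia$. There,
\[
|e^{-i\theta\cdot p_Z}-1|\le|\theta||p_Z|\,e^{C|\theta||a|},\qquad |e^{-i\zeta\cdot(y-ia)}|=e^{-\nu Z^{\gamma-1}|\zeta|}\le Ce^{-\nu Z^\gamma}.
\]
Another application of Cauchy--Schwarz concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:main}

In this section, constants $c,C>0$ depend only on $d,m,\gamma,\lambda_0,A,R,c_0,\bar\kappa$. We write $o(1)$ for a quantity that tends to $0$ as $t_0\to\infty$, uniformly in everything else. The threshold $T_*$ is increased finitely many times.

\subsection{Bootstrap}

Set
\[
\sigma=\frac{3\gamma-1}8,\qquad\delta=\frac{(1-\gamma)\lambda_1}2,\qquad
\lambda(t)=\lambda_1+\delta t^{-\sigma},\qquad\lambda_+(t)=\lambda(t)+\delta .
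\]
Then $0<2\sigma<\gamma$, $\lambda\le\frac34\lambda_0$, $\lambda_+\le\lambda_0$ and $\gamma\lambda_+\le\lambda$. With $N=m+d+4$, define for $k\neq0$
\[
w_k(t)=e^{\lambda(t)\jp{kt}^\gamma}\jp{kt}^N,\qquad u_k(t)=w_k(t)\widehat\rho_k(t).
\]
For the solution given by Proposition~\ref{lwp}, we consider
\begin{gather*}
\mathcal N(t)=\sup_\alpha\big(\|r^\alpha\|_{\lambda(t),m}+\|p^\alpha\|_{\lambda(t),m+1}\big),\qquad
\mathcal D(t)=\sup_{k\ne0}|u_k(t)|,\\
\mathcal T(t)=\sup_\alpha\big(\|r^\alpha\|_{\lambda_+(t),m}+t^{-2}\|p^\alpha\|_{\lambda_+(t),m+1}\big).
\end{gather*}
We have $\mathcal N(t_0)\le A$, and \eqref{samp1} with $\nu=\lambda_0$ gives $\mathcal D(t_0)=o(1)$. Until Section~\ref{s:ccl}, we work on an interval $[t_0,T]$, with $T<T_{\max}$, on which
\begin{equation}\label{boot}
\mathcal N\le2A,\qquad\mathcal D\le1 .
\end{equation}
The support of $r^\alpha$ then moves by at most $\int_{t_0}^T Ct^{-2}\dd t\le1$, so Lemma~\ref{link} applies. Moreover,
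\begin{equation}\label{Edecay}
\|E(t)\|_{L^\infty}\le Ct^{-N}e^{-\lambda_1t^\gamma}.
\end{equation}

\subsection{Estimates on the phases}

\begin{Lem}\label{phases}
On $[t_0,T]$ we have $\mathcal N\le\frac32A$ and $\mathcal T\le Ae^{C(t-t_0)}$. Furthermore, $u_k(t)=o(1)$ whenever $|k|>t^2$.
\end{Lem}

\begin{proof}
For $t\ge T_*$ we have $-\dot\lambda=-\dot\lambda_+=\delta\sigma t^{-1-\sigma}\ge3C_0A\lambda_0t^{-2}$. Since $\gamma\lambda_+\le\lambda$, the inequalities \eqref{energy} hold with $B=3A$, both for $\nu=\lambda$ and for $\nu=\lambda_+$.

For $\nu=\lambda$, \eqref{samp2} and $\mathcal D\le1$ give
\[
\|G^\alpha\|_{\lambda,m+1}\le Ct^2\Big(\sum_{k\ne0}\jp{kt}^{2m-2N}\Big)^{1/2}\le Ct^{-2}.
\]
Hence $\mathcal N\le A+C/t_0\le\frac32A$.

For $\nu=\lambda_+$, Lemma~\ref{samp} gives $\|G^\alpha\|_{\lambda_+,m+1}\le Ct^2\mathcal T$. We multiply the second line of \eqref{energy} by the decreasing factor $t^{-2}$ and add the first. This yields $\mathcal T(t)\le A+C\int_{t_0}^t\mathcal T$, and Gronwall's lemma applies. Note that this part of the argument uses only $\mathcal N\le3A$.

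Finally, \eqref{samp1} with $\nu=\lambda_+$ gives
\begin{equation}\label{high}
|u_k(t)|\le Ce^{Ct}\jp{kt}^Ne^{-\delta\jp{kt}^\gamma}.
\end{equation}
If $|k|>t^2$, then $\jp{kt}^\gamma\ge t^{3\gamma}$. As $3\gamma>1$, the right side is $o(1)$.
\end{proof}

\subsection{Decay estimates}

Multiplying \eqref{Duh} by $w_k(t)$, we obtain
\begin{equation}\label{Volt}
u_k(t)+\sum_{\ell\ne0}\int_{t_0}^tK_{k\ell}(t,s)u_\ell(s)\dd s=w_k(t)\widehat f\big(t_0,k,k(t-t_0)\big),
\end{equation}
where
\[
K_{k\ell}(t,s)=\kappa\,(t-s)\frac{k\cdot\ell}{|\ell|^2}\,\frac{w_k(t)}{w_\ell(s)}\,\widehat f\big(s,k-\ell,k(t-s)\big).
\]

\paragraph{The initial datum.} We use \eqref{fhat} and Lemma~\ref{osc} with $\nu=\lambda_0$. On the right side of \eqref{Volt}, $\zeta=kt$ and $|\theta|\le|\zeta|/t_0$. Since $\lambda\le\frac34\lambda_0$, this term is at most $Ce^{-c\jp{kt}^\gamma}=o(1)$. Taking instead $\zeta=\xi$ and $\theta=\xi/t_0$ gives
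\begin{equation}\label{F0}
|\widehat F_0(\xi)|\le Ce^{-c\jp\xi^\gamma}.
\end{equation}
This bound requires only that $t_0$ be large, and does not use the Penrose condition.

\paragraph{The kernel.} Let $M_k(\tau)=\kappa\tau\widehat F_0(k\tau)$, the kernel of the equation linearized around $F_0$. Although $f$ is not close to $F_0$ in a strong sense, the two kernels are close.

\begin{Lem}\label{kernel}
For $t\in[t_0,T]$ and $0<|k|\le t^2$,
\[
\sum_{\ell\ne0,k}\int_{t_0}^t|K_{k\ell}(t,s)|\dd s+\int_{t_0}^t|K_{kk}(t,s)-M_k(t-s)|\dd s=o(1).
\]
\end{Lem}

\begin{proof}
Put
\[
\eta=kt,\quad\eta'=\ell s,\quad\zeta=\eta-\eta',\quad\theta=\frac{k(t-s)}s,\quad\Gamma=\big(\lambda(s)-\lambda(t)\big)\jp\eta^\gamma .
\]
By \eqref{fhat}, the factor $\widehat f(s,k-\ell,k(t-s))$ obeys the bound of Lemma~\ref{osc} with these $\zeta,\theta$ and with $\nu=\lambda(s)$. Also,
\[
\frac{w_k(t)}{w_\ell(s)}=e^{-\Gamma}\,e^{\lambda(s)(\jp\eta^\gamma-\jp{\eta'}^\gamma)}\,\frac{\jp\eta^N}{\jp{\eta'}^N}.
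\]
We have $|\theta|=|\eta|\int_s^t\tau^{-2}\dd\tau$ and $\lambda(s)-\lambda(t)=\delta\sigma\int_s^t\tau^{-1-\sigma}\dd\tau$. Therefore
\begin{equation}\label{gain}
\Gamma\ge c\,(t-s)\,t^{-1-\sigma}|\eta|^\gamma,\qquad\qquad|\theta|\jp\eta^{\gamma-1}\le Ct_0^{\sigma-1}\,\Gamma .
\end{equation}
In particular, any fixed multiple of $|\theta|\jp\eta^{\gamma-1}$ is at most $\Gamma/2$ once $T_*$ is large.

\medskip\noindent\underline{Step 1: the transport range $|\zeta|\ge|\eta'|$.}
Here $\jp\eta\le2\jp\zeta$, and \eqref{conc} gives $\jp\eta^\gamma\le\jp\zeta^\gamma+\gamma\jp{\eta'}^\gamma$. The loss $C|\theta|\jp\zeta^{\gamma-1}$ in Lemma~\ref{osc} is thus at most $\Gamma/2$. Since $|k|\le t^2$, the factor $(t-s)|k|\jp\theta\jp\eta^N$ is polynomially bounded in $t$. Hence
\[
|K_{k\ell}(t,s)|\le Ct^Ce^{-\Gamma/2}e^{-c|\ell s|^\gamma}.
\]
If $s\le t/2$ then $\Gamma\ge ct^{\gamma-\sigma}$, and if $s\ge t/2$ then $|\ell s|^\gamma\ge ct^\gamma$. After summation in $\ell$ and integration in $s$, this range contributes at most $Ce^{-ct^{\gamma-\sigma}}=o(1)$.

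\medskip\noindent\underline{Step 2: a pointwise bound in the reaction range $|\zeta|\le|\eta'|$.}
Here $\jp\eta\le2\jp{\eta'}$, so $|k|/|\ell|$ and $\jp\eta^N/\jp{\eta'}^N$ are bounded. By concavity,
\[
\jp\eta^\gamma-\jp{\eta'}^\gamma\le\gamma\jp{\eta'}^{\gamma-1}|\zeta|\le\min\big\{\gamma\jp\zeta^\gamma,\ 2\jp\eta^{\gamma-1}|\zeta|\big\}.
\]
Choose $C_1$ so large that the loss in Lemma~\ref{osc} is at most $\frac12(1-\gamma)\lambda_1\jp\zeta^\gamma$ whenever $\jp\zeta>C_1|\theta|$. In that case we use the first term of the minimum and the decaying bound of the lemma. When $\jp\zeta\le C_1|\theta|$, we use the second term, \eqref{gain} and $|\widehat f|\le C$. This gives
\begin{equation}\label{react}
|K_{k\ell}(t,s)|\le C(t-s)\,e^{-\Gamma/2}\Big(e^{-c\jp\zeta^\gamma}+\mathbf 1_{\jp\zeta\le C_1|\theta|}\Big).
\end{equation}

\medskip\noindent\underline{Step 3: the echoes.}
We sum the right side of \eqref{react} over $\ell\ne k$ and integrate in $s$. Set
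\[
h=t^{1+2\sigma}|\eta|^{-\gamma},\qquad J=\frac{|k|h}t,\qquad b=t^\sigma+2C_1J .
\]
Since $2\sigma<\gamma$ and $|k|\le t^2$, for large $T_*$ we have
\[
h\le t/2,\qquad J=|k|^{1-\gamma}t^{2\sigma-\gamma}\le t^{1-6\sigma},\qquad b\le t/4 .
\]

If $t-s\ge h$, then $\Gamma\ge ct^\sigma$. The sum over $\ell$ of the last factor in \eqref{react} is at most $C\jp\theta^d\le Ct^C$. These times contribute $o(1)$.

If $t-s\le h$, then $s\ge t/2$ and $|\theta|\le2J$. For $|\zeta|\ge b$ the indicator vanishes, and these terms contribute at most $Ct^2e^{-ct^{\sigma\gamma}}=o(1)$. What remains is bounded by
\begin{equation}\label{count}
Ch\sum_{\ell\ne k}\big|\{s\in[t-h,t]:\ |kt-\ell s|\le b\}\big| .
\end{equation}
For $(\ell,s)$ occurring here, we have $|\ell-(k+\theta)|\le b/s\le1/2$, because $kt/s=k+\theta$. The point $k+\theta$ runs over a segment of length at most $2J$ starting at $k$. Since $|\ell-k|\ge1$, the sum vanishes unless $J\ge1/4$.

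If $J\ge1/4$, at most $CJ$ lattice points $\ell$ occur, and $b\le Ct^\sigma J$. Each of them satisfies $|\ell|\ge|k|/2$ and corresponds to a set of times of measure at most $2b/|\ell|$. Thus \eqref{count} is at most
\[
C\,\frac{t^\sigma hJ^2}{|k|}=Ct^{7\sigma}|\eta|^{1-3\gamma}=Ct^{7\sigma}|\eta|^{-8\sigma}\le Ct^{-\sigma}=o(1).
\]

\medskip\noindent\underline{Step 4: the diagonal.}
For $\ell=k$ we have $\zeta=k(t-s)$ and $\theta=\zeta/s$, so the indicator in \eqref{react} vanishes when $t_0\ge C_1$. By Step~1, \eqref{react} and \eqref{F0}, the integrals of $|K_{kk}|$ and $|M_k|$ over $\{|\zeta|\ge\log t_0\}$ are $o(1)$.

Now let $|\zeta|\le\log t_0$. From $|\partial_t\log w_k|\le C|k|t^{\gamma-1}$ we get
\[
\Big|\frac{w_k(t)}{w_k(s)}-1\Big|\le Ct_0^{\gamma-1}\log t_0 .
\]
The Vlasov equation gives
\begin{equation}\label{marg}
|\partial_s\widehat f(s,0,\xi)|\le C|\xi|\,\|E(s)\|_{L^\infty}.
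\end{equation}
With \eqref{Edecay}, this yields $|\widehat f(s,0,\zeta)-\widehat F_0(\zeta)|\le Ct_0^{-1}\log t_0$. As $t-s\le\log t_0$, the remaining integral of $|K_{kk}-M_k|$ is at most $Ct_0^{\gamma-1}(\log t_0)^3=o(1)$.
\end{proof}

\begin{Lem}\label{dens}
On $[t_0,T]$ we have $\mathcal D\le1/2$.
\end{Lem}

\begin{proof}
Set $S_k(t)=u_k(t)+\int_{t_0}^tM_k(t-s)u_k(s)\dd s$. If $|k|\le t^2$, then $S_k(t)=o(1)$ by \eqref{Volt}, Lemma~\ref{kernel} and $\mathcal D\le1$. If $|k|>t^2$, then $|k|>s^2$ for all $s\le t$, and $S_k(t)=o(1)$ by Lemma~\ref{phases} and \eqref{F0}.

We use the Paley--Wiener theorem \cite[Chapter~2]{GLS}, where $\widetilde M$ denotes the Laplace transform. If $M\in L^1(\R_+)$ and $1+\widetilde M$ has no zero in $\{\operatorname{Re}z\ge0\}$, then there is $Q\in L^1(\R_+)$ with $\widetilde Q=\widetilde M/(1+\widetilde M)$, and $u+M*u=S$ implies $u=S-Q*S$.

By \eqref{Pen}, this applies to each $M_k$. Moreover, $|\widetilde Q_k|\le c_0^{-1}|\widetilde M_k|$ and $|\widetilde Q_k'|\le c_0^{-2}|\widetilde M_k'|$ on the imaginary axis. Plancherel's theorem and \eqref{F0} give, uniformly in $k$,
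\[
\|Q_k\|_{L^1}\le C\|\jp\tau Q_k\|_{L^2}\le C\|\jp\tau M_k\|_{L^2}\le C .
\]
Hence $\mathcal D=o(1)$.
\end{proof}

\subsection{Conclusion and final asymptotics}\label{s:ccl}

\paragraph{Closing the bootstrap.} Let $T^\star$ be the supremum of the $T<T_{\max}$ such that \eqref{boot} holds on $[t_0,T]$. Suppose that $T^\star<\infty$. Then $T^\star<T_{\max}$ by Proposition~\ref{lwp}, and by lower semicontinuity the bounds of Lemmas~\ref{phases} and~\ref{dens} hold at $T^\star$.

The truncated quantities $\mathcal N_L$ and $\mathcal T_L$ are finite and continuous beyond $T^\star$. As long as $\mathcal N_L\le3A$, the proof of Lemma~\ref{phases} gives $\mathcal T_L\le Ae^{C(t-t_0)}$. Apply the interpolation inequality
\[
\|g\|_{\lambda,s}\le\|g\|_{\lambda_+,s}^{\lambda/\lambda_+}\,\|g\|_{H^s}^{1-\lambda/\lambda_+}
\]
to the increments of $r^\alpha$ and $p^\alpha$ between $T^\star$ and $t$. For $t$ near $T^\star$ it gives $\mathcal N_L(t)\le\frac32A+C'(t-T^\star)^{\delta/\lambda_0}$, where $C'$ depends on the solution but not on $L$.

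Consequently $\mathcal N\le2A$ and \eqref{high} hold on an interval $[T^\star,T^\star+\varepsilon]$. On this interval $u_k\to0$ uniformly as $|k|\to\infty$, so $\mathcal D$ is continuous. Thus \eqref{boot} holds past $T^\star$, a contradiction. We conclude that $T^\star=T_{\max}=\infty$, which proves items 1 and 2. Uniqueness follows from \cite{Loe}.

\paragraph{The asymptotic state.} By \eqref{sys}, $\|\partial_tr^\alpha\|_{L^2}\le Ct^{-2}$. Hence $r^\alpha(t)$ converges in $L^2$, uniformly in $\alpha$, to some $r_\infty^\alpha\ge0$ supported in $B(c^\alpha,R+2)$, with $\|r^\alpha_\infty\|_{\lambda_1,m}\le2A$. Set $F_\infty=\int_Ir_\infty^\alpha\dd\mu(\alpha)$.

By \eqref{fhat}, $\widehat f(t,0,\xi)\to\widehat F_\infty(\xi)$, and the rate follows from \eqref{marg} and \eqref{Edecay}. For $k\ne0$, apply Lemma~\ref{osc} with $\zeta=kt+\xi$ and $\theta=\xi/t$, and use $\jp{kt+\xi}^\gamma\ge|kt|^\gamma-|\xi|^\gamma$. Narrow convergence follows from L\'evy's theorem. This proves item 3. \qed

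\section{Application to cold data}\label{s:cold}

We now prove Theorem~\ref{cold}. We translate time so that the datum is given at $t=1$, and show that the solution enters the regime of Theorem~\ref{main}.

\paragraph{Decomposition into expanding phases.} Regard $\rho_0^\alpha$ and $v_0^\alpha$ as periodic functions on $\R^d$. Take $\psi_0\in\mathcal G^\gamma(\R;[0,1])$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $\varepsilon>0$, set
\[
\psi(y)=\psi_0\big(\varepsilon\log(|y|/\varepsilon)\big).
\]
This function is supported in $B(0,\varepsilon)$, equals $1$ on $B(0,\varepsilon e^{-1/\varepsilon})$, and satisfies $|y||\nabla\psi|\le C\varepsilon$.

Choose nonnegative $\omega_1,\dots,\omega_n\in\mathcal G^\gamma$ whose periodic translates sum to $1$, with $\omega_j$ supported in $B(x_j,\varepsilon e^{-1/\varepsilon})$ and $x_j\in[0,2\pi]^d$. The new labels are the pairs $(\alpha,j)$, with the product of $\mu$ and the uniform probability. Omitting them from the notation, we set $r_0=n(2\pi)^{-d}\omega_j\rho_0^\alpha$. If $r_0\equiv0$ we take $p_0=0$. Otherwise, with $q=v_0^\alpha(x_j)-x_j$, we take
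\[
p_0(y)=\psi(y-x_j)\big(v_0^\alpha(y)-y-q\big)+\psi_0\big(\varepsilon|y-x_j|-2\big)\,q .
\]
Then $y+p_0=v_0^\alpha$ on $\supp r_0$, so $f_0=\mathcal I_1(\boldsymbol r_0,\boldsymbol p_0)$. Since $|v_0^\alpha(y)-y-q|\le C|y-x_j|$, we have for $\tau\in[0,1]$
\[
\mathrm{Id}+\tau Dp_0=(1-\tau\psi)\mathrm{Id}+\tau\psi\,Dv_0^\alpha(x_j)+O(\varepsilon).
\]
The point $x_j$ lies within $\varepsilon$ of $\supp\rho_0^\alpha$. By \eqref{exp}, we can therefore fix $\varepsilon$ so that $\det(\mathrm{Id}+\tau Dp_0)\ge c_1/2$ on $\R^d$, for all labels and all $\tau\in[0,1]$. We then fix $R$ such that $B(0,R)$ contains all the supports.

\paragraph{The free solution.} The map $\Psi_\tau=\mathrm{id}+\tau p_0$ is a proper local diffeomorphism of $\R^d$, hence a diffeomorphism. With $\tau=1-1/t$, the solution of \eqref{sys} for $\kappa=0$ is
\[
\bar p=p_0\circ\Psi_\tau^{-1},\qquad\bar r=\frac{r_0}{\det D\Psi_\tau}\circ\Psi_\tau^{-1}.
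\]
It is supported in $B(0,R)$. The class $\mathcal G^\gamma$ is stable under composition and inversion, with bounds depending only on the Gevrey constants and on a lower bound for the Jacobian \cite{Kom}. Hence there are $\bar\lambda,\bar A>0$ such that, for all labels and all $t\ge1$,
\[
\|\bar r(t)\|_{\bar\lambda,m+1}+\|\bar p(t)\|_{\bar\lambda,m+2}\le\bar A .
\]
Set
\[
A=\bar A+1,\qquad\nu(t)=\bar\lambda\,e^{-C_0A(1-1/t)},\qquad\lambda_0=\bar\lambda\,e^{-C_0A}.
\]
Let $T_*$ be given by Theorem~\ref{main} for the parameters $\lambda_0$, $A$, $R+2$, $c_0=1/2$ and $\bar\kappa=1$. None of these numbers depends on $\kappa$.

\paragraph{Stability up to time $T_*$.} Let $(r,p)$ solve \eqref{sys} from $t=1$, with all centres at the origin. The differences $\widetilde r=r-\bar r$ and $\widetilde p=p-\bar p$ vanish initially and satisfy
\begin{align*}
\partial_t\widetilde r+t^{-2}p\cdot\nabla\widetilde r&=-t^{-2}\big(\widetilde r\Div p+\Div(\bar r\,\widetilde p)\big),\\
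\partial_t\widetilde p+t^{-2}(p\cdot\nabla)\widetilde p&=-t^{-2}(\widetilde p\cdot\nabla)\bar p+G .
\end{align*}
Let $\mathcal E(t)$ be the supremum over the labels of $\|\widetilde r\|_{\nu,m}+\|\widetilde p\|_{\nu,m+1}$, first with truncated norms. While $\mathcal E\le1$, we have $\|r\|_{\nu,m}+\|p\|_{\nu,m+1}\le A$, and $\nu$ satisfies the hypothesis of Lemma~\ref{tame}. Lemma~\ref{samp}, with $\bar\lambda$ as the upper bound for the radius, gives $\|G\|_{\nu,m+1}\le C|\kappa|t^2$. By Lemma~\ref{tame},
\[
\mathcal E(t)\le C\int_1^t\big(\mathcal E(s)+|\kappa|s^2\big)\dd s .
\]
For $|\kappa|$ small, Gronwall's lemma and Proposition~\ref{lwp} show that the solution exists on $[1,T_*]$ and satisfies $\mathcal E\le C(T_*)|\kappa|<1$. This bound is uniform in the truncation.

Outside $B(0,R)$ the characteristics have speed $t^{-2}|\widetilde p|$. For $|\kappa|$ small, $\supp r$ therefore stays in $B(0,R+1)$. By Lemma~\ref{link}, $\mathcal I_t(\boldsymbol r,\boldsymbol p)$ solves \eqref{VP} on $[1,T_*]$.

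\paragraph{Conclusion.} At time $T_*$ the phases belong to $\mathcal P(\lambda_0,A,R+2)$. By \eqref{F0}, the integral in \eqref{Pen} for their velocity marginal is bounded independently of $\kappa$. This marginal is thus Penrose stable with constant $1/2$ when $|\kappa|$ is small.

Theorem~\ref{main} now continues the solution for all times and gives its decay and its limit. On $[1,T_*]$, the stated bound on $\widehat\rho_k$ follows from \eqref{samp1}. Uniqueness again follows from \cite{Loe}.

Finally, let $I$ be finite. The sum \eqref{atoms} has at most $Ct^d$ nonzero terms. For large $t$ each map $y\mapsto y+p(t,y)/t$ is injective, so every atom has mass at most $Ct^{-d}$. Since $\rho(t,\cdot)$ converges uniformly to the total mass, which is positive, there are at least $ct^d$ atoms at every point. \qed

\begin{thebibliography}{99}\small
\bibitem{BCH} M.~Badsi, N.~Crouseilles, D.~Han-Kwan, Convergence of a multi-fluid scheme for the Vlasov--Poisson system, arXiv:2609.18810.
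\bibitem{BEH} A.~Baradat, L.~Ertzbischoff, D.~Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.
\bibitem{Bed} J.~Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021).
\bibitem{BMM} J.~Bedrossian, N.~Masmoudi, C.~Mouhot, Landau damping: paraproducts and Gevrey regularity, \emph{Ann. PDE} 2 (2016).
\bibitem{CM} E.~Caglioti, C.~Maffei, Time asymptotics for solutions of Vlasov--Poisson equation in a circle, \emph{J. Stat. Phys.} 92 (1998).
\bibitem{DD} R.~Danchin, B.~Ducomet, On the global existence for the compressible Euler--Poisson system, and the instability of static solutions, \emph{J. Evol. Equ.} 21 (2021).
\bibitem{Daw} J.~M.~Dawson, Plasma oscillations of a large number of electron beams, \emph{Phys. Rev.} 118 (1960).
\bibitem{FOPW} P.~Flynn, Z.~Ouyang, B.~Pausader, K.~Widmayer, Scattering map for the Vlasov--Poisson system, \emph{Peking Math. J.} 6 (2023).
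\bibitem{GS} M.~Grassin, D.~Serre, Existence de solutions globales et r\'eguli\`eres aux \'equations d'Euler pour un gaz parfait isentropique, \emph{C. R. Acad. Sci. Paris} 325 (1997).
\bibitem{Gre} E.~Grenier, Oscillations in quasineutral plasmas, \emph{Comm. Partial Differential Equations} 21 (1996).
\bibitem{GNR} E.~Grenier, T.~Nguyen, I.~Rodnianski, Landau damping for analytic and Gevrey data, \emph{Math. Res. Lett.} 28 (2021).
\bibitem{GLS} G.~Gripenberg, S.-O.~Londen, O.~Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{HV} H.~J.~Hwang, J.~J.~L.~Vel\'azquez, On the existence of exponentially decreasing solutions of the nonlinear Landau damping problem, \emph{Indiana Univ. Math. J.} 58 (2009).
\bibitem{IPWW} A.~Ionescu, B.~Pausader, X.~Wang, K.~Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, arXiv:2405.04473.
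\bibitem{Kom} H.~Komatsu, The implicit function theorem for ultradifferentiable mappings, \emph{Proc. Japan Acad. Ser. A} 55 (1979).
\bibitem{LO} C.~D.~Levermore, M.~Oliver, Analyticity of solutions for a generalized Euler equation, \emph{J. Differential Equations} 133 (1997).
\bibitem{LZ} Z.~Lin, C.~Zeng, Small BGK waves and nonlinear Landau damping, \emph{Comm. Math. Phys.} 306 (2011).
\bibitem{Loe} G.~Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006).
\bibitem{MMZ} A.~Majda, G.~Majda, Y.~Zheng, Concentrations in the one-dimensional Vlasov--Poisson equations I, \emph{Physica D} 74 (1994).
\bibitem{MV} C.~Mouhot, C.~Villani, On Landau damping, \emph{Acta Math.} 207 (2011).
\bibitem{Zak} V.~E.~Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, \emph{Funct. Anal. Appl.} 14 (1980).
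\bibitem{ZM} Y.~Zheng, A.~Majda, Existence of global weak solutions to one-component Vlasov--Poisson and Fokker--Planck--Poisson systems in one space dimension with measures as initial data, \emph{Comm. Pure Appl. Math.} 47 (1994).
\end{thebibliography}
\end{document}
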